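# Sets avoiding unit distances have density at most (1+√2+o(1))^(−d)

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ambrus, Csiszárik, Matolcsi, Varga and Zsámboki proved Erdős's conjecture that $m_1(\mathbb R^2)<2^{-2}$. We prove $m_1(\mathbb R^d)<2^{-d}$ in every sufficiently large dimension, with an exponential saving: $m_1(\mathbb R^d)\le(1+\sqrt2+o(1))^{-d}$. The best previous base was $2$, and no base above $3\sqrt3/2\approx2.598$ is possible. The result follows from an asymptotically sharp inequality of Brunn–Minkowski type. We also slightly lower the planar bound.

## 1. Results

A set is *1-avoiding* if no two of its points are at distance 1. Let $m_1(\mathbb R^d)$ be the supremum of the upper densities of measurable 1-avoiding subsets of $\mathbb R^d$. We write $|E|$ for Lebesgue measure, $B_r$ for the closed ball of radius $r$ about the origin, and $v_d=|B_1|$.

### Previous work

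Ambrus et al. [1] proved $m_1(\mathbb R^2)\le0.2470<1/4$. Before rounding, their bound is $0.246997\ldots$, and I know of no better published bound. Dúcz and Varga [5] gave another proof that $m_1(\mathbb R^2)<1/4$.

In dimension $d$ the corresponding threshold is $2^{-d}$. The bound $m_1(\mathbb R^d)\le2^{-d}$ would have followed from a conjecture of Moser, Larman and Rogers [8] on subsets of the unit ball, but that conjecture is false [10]. Keleti, Matolcsi, de Oliveira Filho and Ruzsa [7] proved that the density is below $2^{-d}$ for sets with *block structure*. These are unions of blocks in which distances within a block are less than 1 and distances between blocks exceed 1.

For general sets, Bachoc, Passuello and Thiery [2] proved $m_1(\mathbb R^d)\le(1.268+o(1))^{-d}$. The current bounds are
$$
\left(\tfrac{3\sqrt3}{2}+o(1)\right)^{-d}\le m_1(\mathbb R^d)\le(2+o(1))^{-d}.
$$
The upper bound is due to Davies [3], and the lower bound to Hoffman [6] and Davies [4]. Davies conjectured that one of these two bases is tight. His numerical upper bounds for $4\le d\le24$ all exceed $2^{-d}$. To my knowledge, $m_1(\mathbb R^d)\le2^{-d}$ was not known for any $d\ge3$.

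### What is new

**Theorem 1.** As $d\to\infty$,
$$
m_1(\mathbb R^d)\le(1+\sqrt2+o(1))^{-d}.
$$
In particular, $m_1(\mathbb R^d)<2^{-d}$ for all sufficiently large $d$.

This extends the inequality of [1] to all large dimensions and shows that the base 2 is not tight. It follows from the next theorem.

**Theorem 2.** Let $0<\rho\le1/\sqrt2$ and $0<\eta<1$. For all $d\ge d_0(\rho,\eta)$, every compact 1-avoiding set $K\subset\mathbb R^d$ satisfies
$$
|K+B_\rho|\ge(1+2\rho-\eta)^d\,|K|.
$$

The constant $1+2\rho$ is best possible, as a ball of radius just below $1/2$ shows.

*Proof of Theorem 1 from Theorem 2.* Let $A$ be measurable and 1-avoiding, and let $d\ge d_0(1/\sqrt2,\eta)$. Every compact $K\subset A\cap B_T$ has $|K|\le(1+\sqrt2-\eta)^{-d}|B_{T+1}|$. By inner regularity the same bound holds for $|A\cap B_T|$. Divide by $|B_T|$ and let $T\to\infty$. ∎

The measurable chromatic number of $\mathbb R^d$ is at least $1/m_1(\mathbb R^d)$. Davies [3, Theorem 1.1] proved that for $d\ge5$ it equals both ordinary chromatic numbers $\chi(\mathbb R^d)$ and $\chi(\mathbb Q^d)$. So his lower bound $(2+o(1))^d$ improves as well.

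**Corollary.** $\chi(\mathbb R^d)\ge(1+\sqrt2+o(1))^d$, and the same holds for $\chi(\mathbb Q^d)$.

Theorem 1 is asymptotic and says nothing about small dimensions. In the plane, a separate argument gives the following.

**Theorem 3.** $m_1(\mathbb R^2)\le0.246990$.

The gain over $0.246997\ldots$ is very small, and the proof uses the computer-verified certificate of [1]. Theorems 1 and 2 are the main results. Their proofs use no computation and none of the earlier bounds.

### Outline and sources of ideas

For sets with block structure, Theorem 2 is explained by the isodiametric and Brunn–Minkowski inequalities, used in [7] with $\rho=1/2$. Our task is to do without blocks.

Suppose that $|K+B_\rho|$ grows too slowly with $\rho$. Then $K+B_\rho$ carries a reversible random walk that spreads over a large volume. To each position of the walk we attach a nearby point of $K$.

Because $\rho<1/\sqrt2$, the attached point is, after a short time, within distance 1 of its initial position with probability bounded below. Positive definiteness shows that the smallest distance occurring with such a probability can only increase gradually. It cannot pass through the forbidden value, so it stays below 1 at every fixed time. But the part of $K$ within distance 1 of a typical point of $K$ has volume at most about $|B_{1/2}|$. This contradicts the spreading.

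Several ingredients adapt classical ideas:

- the radius $1/\sqrt2$, from the packing bounds of Blichfeldt and Rankin;
- a subset of least expansion, as in Petridis's proof of Plünnecke's inequality;
- Brooks's test function, relating volume growth to the spectrum;
- the truncation method of Nash and Grigor'yan for heat kernel bounds;
- the spectral argument behind K. Ball's Markov type of Hilbert space.

Radial autocorrelations are the standard tool in this subject. I claim no priority for Lemma 4, which may overlap with the Fourier analysis in [3].

## 2. Two estimates for pairs

**Lemma 4.** Let $d\ge5$, let $K\subset\mathbb R^d$ be compact and 1-avoiding, and let $\varphi\in L^2$ be nonnegative and vanish outside $K$. Then
$$
\iint_{|x-x'|\le1}\varphi(x)\varphi(x')\,dx\,dx'\le4d\,2^{-d}v_d\,\|\varphi\|_2^2, \tag{1}
$$
and for $0<\varepsilon\le1/2$,
$$
\iint_{\left||x-x'|^2-1\right|\le\varepsilon}\varphi(x)\varphi(x')\,dx\,dx'\le2d^2\varepsilon^{d/2}v_d\,\|\varphi\|_2^2. \tag{2}
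$$

*Proof.* Normalize so that $\|\varphi\|_2=1$. Let $g(r)$ be the average of $\int\varphi(x)\varphi(x+y)\,dx$ over the sphere $|y|=r$. Then $g\ge0$, $g(0)=1$, and $y\mapsto g(|y|)$ is continuous and positive definite. The distance set of $K$ is compact and omits 1, so **$g$ vanishes on a neighbourhood of 1**. The left sides of (1) and (2) equal $dv_d\int g(r)r^{d-1}dr$ over the corresponding ranges of $r$.

Let $n=2m+3$ be the odd member of $\{d-1,d\}$. Restrict $g(|y|)$ to $\mathbb R^n$ and apply Bochner's theorem. This gives $g(r)=\mathbb E\cos(rT\theta_1)$, where $T\ge0$ is a random variable and $\theta$ is an independent uniform unit vector in $\mathbb R^n$.

The density of $|\theta_1|$ on $[0,1]$ is $b(1-u^2)^m$. Here $b\le m+1$, because $1-u^2\ge1-u$. Put $H(x)=\mathbb E\cos(Tx)$. Then $H$ is continuous, $|H|\le1$, and
$$
r^{2m+1}g(r)=b\int_0^rH(x)(r^2-x^2)^m\,dx. \tag{3}
$$
Differentiate (3) $j$ times with respect to $r^2$ at $r=1$, for $j=0,\dots,m$. No boundary terms arise, and we obtain $\int_0^1H(x)(1-x^2)^{m-j}dx=0$. Hence
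$$
\int_0^1H(x)p(x)\,dx=0\quad\text{for every even polynomial $p$ of degree at most }2m. \tag{4}
$$

Multiply (3) by $r$ and integrate:
$$
\int_0^1g(r)r^{n-1}dr=\frac b{2m+2}\int_0^1H(x)(1-x^2)^{m+1}dx.
$$
By (4), we may replace $(1-x^2)^{m+1}$ by $(-1)^{m+1}2^{-2m-1}T_{2m+2}(x)$, where $T_{2m+2}$ is the Chebyshev polynomial. Indeed, both polynomials are even and have the same leading term. Since $|T_{2m+2}|\le1$ on $[0,1]$, the right side is at most $2^{-2m-2}\le4\cdot2^{-d}$. As $r^{d-1}\le r^{n-1}$ on $[0,1]$, this proves (1).

By (4) again, the integral $\int_0^r$ in (3) may be replaced by $\int_1^r$. Therefore
$$
r^{2m+1}g(r)\le(m+1)\,|r-1|\,|r^2-1|^m\le(m+1)|r^2-1|^{m+1}.
$$
The range $|r^2-1|\le\varepsilon$ has length at most $2\varepsilon$, and on it $r^{d-1}\le\frac32r^{2m+1}$. The integral of $g(r)r^{d-1}$ over this range is thus at most $3(m+1)\varepsilon^{m+2}\le2d\,\varepsilon^{d/2}$. This proves (2). ∎

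## 3. A random walk on a slowly growing set

In Sections 3 and 4, $d$ tends to infinity along some sequence. Sets, kernels and the numbers $D,\Lambda$ depend on $d$. Parameters described as fixed do not.

Let
$$
\gamma_s(y)=\left(\frac d{2\pi s}\right)^{d/2}e^{-d|y|^2/(2s)}.
$$
This probability density has Fourier transform $e^{-s|\xi|^2/(2d)}$, and $\gamma_s*\gamma_t=\gamma_{s+t}$. Integrating it over $B_{\sqrt s}$ shows that
$$
v_d\sup\gamma_s\le(e/s)^{d/2}. \tag{5}
$$

**Lemma 5.** Fix $h,s>0$ and $0\le\alpha<\beta$. Let $U$ be compact with $|U|>0$, let $S=U+B_h$, and suppose that $|S|\le e^{\alpha hd+o(d)}|U|$. For large $d$ there are a measurable $L\subset S$ with $|L|>0$ and a number $D\ge e^{-\beta^2sd/8}$ such that the kernel
$$
k(z,z')=\frac{\gamma_s(z-z')}{2D}\qquad(z,z'\in L)
$$
satisfies
$$
\int_Lk(z,z')\,dz'\le1\quad(z\in L),\qquad\iint_{L\times L}k\ge\frac{|L|}{100}. \tag{6}
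$$

*Proof.* Consider the norm $\|f\|_*=\langle f,\gamma_s*f\rangle^{1/2}=\|\gamma_{s/2}*f\|_2$, and put
$$
D=\sup\left\{\|1_E\|_*^2/|E|:\ E\subset S,\ |E|>0\right\}\in(0,1].
$$

*The lower bound on $D$.* Fix $\alpha'\in(\alpha,\beta)$, put $a=\alpha'd/2$, and let
$$
\psi(z)=\left(e^{-a\operatorname{dist}(z,U)}-e^{-ah}\right)_+.
$$
This Lipschitz function is supported in $S$ and takes values in $[0,1]$. Almost everywhere, $|\nabla\psi|\le a(\psi+e^{-ah}1_S)$. We have $\|\psi\|_2\ge(1-e^{-ah})|U|^{1/2}$, while the growth hypothesis gives $e^{-ah}|S|^{1/2}=o(|U|^{1/2})$. Hence $\|\nabla\psi\|_2\le(1+o(1))a\|\psi\|_2$. By Plancherel's theorem and Jensen's inequality,
$$
\frac{\|\psi\|_*^2}{\|\psi\|_2^2}\ge\exp\left(-\frac s{2d}\,\frac{\|\nabla\psi\|_2^2}{\|\psi\|_2^2}\right)\ge e^{-\alpha'^2sd/8-o(d)}.
$$
On the other hand, $\psi=\int_0^11_{\{\psi>y\}}\,dy$. Minkowski's and Chebyshev's inequalities give
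$$
\|\psi\|_*\le\sqrt D\int_0^1\min\left(|S|^{1/2},\frac{\|\psi\|_2}y\right)dy
=\sqrt D\,\|\psi\|_2\left(1+\log\frac{|S|^{1/2}}{\|\psi\|_2}\right).
$$
The last factor is $O(d)$. So $D\ge e^{-\beta^2sd/8}$ for large $d$.

*The set $L$.* Choose $E\subset S$ of positive measure with $\|1_E\|_*\ge0.9\sqrt{D|E|}$, and let
$$
L=\{z\in E:(\gamma_s*1_E)(z)\le2D\}.
$$
The first inequality in (6) is immediate. Since $\int_E\gamma_s*1_E\le D|E|$, we have $|E\setminus L|\le|E|/2$. Thus $\|1_{E\setminus L}\|_*\le\sqrt{D|E|/2}$, and the triangle inequality gives $\|1_L\|_*\ge0.19\sqrt{D|E|}$. It follows that $|L|>0$ and $\iint k=\|1_L\|_*^2/(2D)\ge|L|/100$. ∎

Let $P$ be the operator on $L^2(L)$ with kernel $k$, and let $k_n$ be the kernel of $P^n$. The operator $P$ is positive semidefinite because $\widehat{\gamma_s}>0$. By (6) and Schur's test, its norm is at most 1. Also by (6), $\sup k_n$ is nonincreasing in $n$. Finally,
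$$
k_n(z,z')\le e^{\beta^2nsd/8}\gamma_{ns}(z-z'),\qquad100^{-n}\le\frac1{|L|}\iint k_n\le1. \tag{7}
$$
The lower bound in (7) is Jensen's inequality for the spectral measure of $1_L$.

**Lemma 6.** In the setting of Lemma 5, fix $R>0$ and suppose that
$$
c:=\frac s8\left(\frac1{R^2}-\beta^2\right)-\frac{s^2}{16R^4}>0. \tag{8}
$$
Then there is an $n_0$, independent of $d$, such that $\sup k_n\le2/|B_R|$ for all $n\ge n_0$.

*Proof.* Put $V=|B_R|$. We first show that if $u,u'\in L^2(L)$ are nonnegative and each vanishes outside a set of measure at most $V$, then
$$
\langle u',Pu\rangle\le e^{-cd}\|u\|_2\|u'\|_2. \tag{9}
$$
By the Riesz rearrangement inequality [9, Theorem 3.7], $\langle u',\gamma_s*u\rangle$ does not decrease when $u,u'$ are replaced by their symmetric decreasing rearrangements. These are supported in $B_R$.

Put $\tau=1/(2R^2)$ and $w(z)=e^{-\tau d|z|^2/2}$. For $z\in B_R$,
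$$
\frac{(\gamma_s*w)(z)}{w(z)}=(1+\tau s)^{-d/2}\exp\left(\frac{d\tau^2s|z|^2}{2(1+\tau s)}\right)\le\exp\left(-\frac{sd}{8R^2}+\frac{s^2d}{16R^4}\right),
$$
where we used $\log(1+x)\ge x-x^2/2$. By Schur's test, the right side bounds the norm of the operator with kernel $\gamma_s(z-z')$ on $L^2(B_R)$. Multiplying by $e^{\beta^2sd/8}$ gives (9).

Now fix $z\in L$, and put $f_n=k_n(z,\cdot)$ and $u_n=(f_n-1/V)_+$. Since $\int f_n\le1$, the set $\{u_n>0\}$ has measure at most $V$. By (6),
$$
f_{n+1}=Pf_n\le Pu_n+1/V. \tag{10}
$$
So $u_{n+1}\le Pu_n$, and (9) with $u'=u_{n+1}$ gives $\|u_{n+1}\|_2\le e^{-cd}\|u_n\|_2$.

Every row $k(z',\cdot)$ has squared $L^2$ norm at most $\sup k$, and so does $u_1$. Hence (10) and Cauchy–Schwarz give
$$
\sup k_{n+1}\le1/V+e^{-c(n-1)d}\sup k.
$$
By (5) and (7), $V\sup k\le\big(Re^{\beta^2s/8}\sqrt{e/s}\big)^d$. The second term is therefore at most $1/V$ once $n$ exceeds a constant independent of $d$. ∎

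## 4. Proof of Theorem 2

The following proposition is the main step.

**Proposition 7.** Fix $0<\rho<1/\sqrt2$, $h>0$, $\alpha\ge0$ and $\ell\ge1$. Suppose that, along a sequence $d\to\infty$, we have:

- a compact 1-avoiding set $K\subset\mathbb R^d$;
- a compact set $U$ with $|U|>0$ such that $S=U+B_h$ satisfies $|S|\le e^{\alpha hd+o(d)}|U|$;
- a measurable function $\pi\ge0$ on $S\times K$ that vanishes when $|x-z|>\rho$ and satisfies
$$
\int_K\pi(z,x)\,dx=1,\qquad\int_S\pi(z,x)\,dz\le\Lambda\le(\ell+o(1))^d
$$
for almost every $z$ and almost every $x$, respectively.

Then $\alpha\ell\ge2$.

*Proof.* Suppose that $\alpha\ell<2$.

**Step 0: constants.** We fix the following in order, all independent of $d$.

1. Choose $R>\ell/2$ and $\beta>\alpha$ with $\beta R<1$. Choose $\sigma$ with $\sqrt2\rho<\sigma<1$.
2. Choose $t>0$ so small that
$$
\sqrt2\,\exp\left(\frac{\beta^2t}8-\frac{(1-\sigma)^2}{4t}\right)<1. \tag{11}
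$$
3. Choose $\varepsilon\in(0,1/2]$ so small that
$$
\ell\,e^{\beta^2t/8}\sqrt{e\varepsilon/t}<1. \tag{12}
$$
4. Choose an integer $N\ge1/\varepsilon$ so large that $s=t/N$ satisfies (8).

Apply Lemma 5 with these $s$ and $\beta$ to obtain $L$, $P$ and $k_n$. For $n\ge1$, define a measure on quadruples $(z,x,z',x')\in(L\times K)^2$ by
$$
d\mu_n=\frac1{|L|}\,k_n(z,z')\,\pi(z,x)\,\pi(z',x')\,dz\,dx\,dz'\,dx'.
$$
By (7), its total mass lies in $[100^{-n},1]$. Put
$$
p_n=\liminf_{d\to\infty}\mu_n\{|x-x'|\le1\}.
$$
We will show both that $p_n=0$ for large $n$ and that $p_n>0$ for all $n\ge N$.

**Step 1: consequences of Lemma 4.** Let $\varphi(x)=\int_L\pi(z,x)\,dz$. Then $\varphi\le\Lambda$ and $\int\varphi=|L|$, so $\|\varphi\|_2^2\le\Lambda|L|$. The $(x,x')$-marginal of $\mu_n$ has density at most
$$
|L|^{-1}(\sup k_n)\,\varphi(x)\varphi(x').
$$
For $n\ge n_0$, Lemma 6 and (1) give $\mu_n\{|x-x'|\le1\}\le8d\,\Lambda\,(2R)^{-d}$. Since $2R>\ell$,
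$$
p_n=0\qquad(n\ge n_0). \tag{13}
$$
For $n\ge N$, (5) and (7) give $v_d\sup k_n\le v_d\sup k_N\le e^{\beta^2td/8}(e/t)^{d/2}$. So (2) and (12) yield
$$
\mu_n\left\{\left||x-x'|^2-1\right|\le\varepsilon\right\}\le2d^2\Lambda\,e^{\beta^2td/8}(e\varepsilon/t)^{d/2}\longrightarrow0\qquad(n\ge N). \tag{14}
$$

**Step 2: $p_N>0$.** Write $y=x-z$ and $y'=x'-z'$, so that $|y|,|y'|\le\rho$. Let $Y_i(z)=\int(x_i-z_i)\pi(z,x)\,dx$. Since $P$ is positive semidefinite,
$$
\int y\cdot y'\,d\mu_N=\frac1{|L|}\sum_{i=1}^d\langle Y_i,P^NY_i\rangle\ge0.
$$
Thus the mean of $|y-y'|^2$ under the normalized measure $\mu_N$ is at most $2\rho^2$. By Markov's inequality,
$$
\mu_N\{|y-y'|\le\sigma\}\ge\left(1-\frac{2\rho^2}{\sigma^2}\right)100^{-N}.
$$
The right side is positive and independent of $d$.

Next, $\int e^{d|u|^2/(4t)}\gamma_t(u)\,du=2^{d/2}$. Hence (7) and (11) give
$$
\mu_N\{|z-z'|>1-\sigma\}\le e^{\beta^2td/8}\,2^{d/2}\,e^{-d(1-\sigma)^2/(4t)}\longrightarrow0.
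$$
Since $|x-x'|\le|y-y'|+|z-z'|$, we conclude that $p_N>0$.

**Step 3: if $n\ge N$ and $p_n>0$, then $p_{n+1}>0$.** Fix $\lambda>0$, and put
$$
M_j=\int e^{-\lambda|x-x'|^2}d\mu_j\qquad(j\ge1).
$$
Write $e^{-\lambda|x-x'|^2}=\mathbb E\,e^{i\omega\cdot(x-x')}$ with $\omega$ a Gaussian vector. Let $F_\omega(z)=\int e^{i\omega\cdot x}\pi(z,x)\,dx$. Then $|F_\omega|\le1$ and
$$
M_j=|L|^{-1}\,\mathbb E\langle F_\omega,P^jF_\omega\rangle.
$$
By the spectral theorem, $M_j=\int_{[0,1]}u^j\,d\nu(u)$ for a positive measure $\nu$ of mass at most 1 that does not depend on $j$. Hölder's inequality therefore gives
$$
M_{n+1}\ge M_n^{1+1/n}.
$$

By (14), $\liminf_d\mu_n\{|x-x'|^2\le1-\varepsilon\}=p_n$. Hence $\liminf_dM_n\ge p_ne^{-\lambda(1-\varepsilon)}$. Since $n\ge1/\varepsilon$, we have $(1-\varepsilon)(1+1/n)\le1$, and so
$$
\liminf_dM_{n+1}\ge p_n^2e^{-\lambda}.
$$
Applying (14) to $\mu_{n+1}$, we also have
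$$
M_{n+1}\le\mu_{n+1}\{|x-x'|\le1\}+o(1)+e^{-\lambda(1+\varepsilon)}.
$$
Together these give $p_{n+1}\ge e^{-\lambda}(p_n^2-e^{-\lambda\varepsilon})$. This is positive if $\lambda$ is chosen large enough.

Steps 2 and 3 show that $p_n>0$ for all $n\ge N$, contradicting (13). ∎

*Proof of Theorem 2.* Suppose that for infinitely many $d$ there is a compact 1-avoiding $K\subset\mathbb R^d$ with $|K+B_\rho|<(1+2\rho-\eta)^d|K|$. Fix $\rho_0\in(0,\rho)$ and a positive integer $J$ such that, with $h=\rho_0/J$,
$$
1+2\rho_0(1-h)>1+2\rho-\eta. \tag{15}
$$

For each such $d$, take a grid of closed cubes of diameter at most $(\rho-\rho_0)/2$. Let $\mathcal Q$ be the finite family of cubes that meet $K$. As the distance set of $K$ is compact, we may take the grid so fine that $\bigcup\mathcal Q$ is 1-avoiding. For $0\le j\le J$, define
$$
\Lambda_j=\min_{K'}\frac{|K'+B_{jh}|}{|K'|},
$$
where $K'$ runs over the nonempty unions of cubes of $\mathcal Q$. Since $K\subset\bigcup\mathcal Q$ and $\bigcup\mathcal Q+B_{\rho_0}\subset K+B_\rho$,
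$$
1=\Lambda_0\le\Lambda_1\le\dots\le\Lambda_J\le(1+2\rho-\eta)^d.
$$
Pass to a subsequence along which $\Lambda_j^{1/d}\to\ell_j$ for every $j$. Then $\ell_0=1$ and $\ell_J\le1+2\rho-\eta$.

Fix $j\ge1$. Let $K'=\bigcup_{i\in I}Q_i$ attain $\Lambda_j$, and put
$$
U=K'+B_{(j-1)h},\qquad S=U+B_h=K'+B_{jh}.
$$
Then $|S|/|U|\le\Lambda_j/\Lambda_{j-1}=e^{\alpha hd+o(d)}$, where $\alpha=h^{-1}\log(\ell_j/\ell_{j-1})$.

Let $q$ be the volume of one cube, and let $S_i=Q_i+B_{jh}$. By minimality,
$$
\Big|\bigcup_{i\in I'}S_i\Big|\ge\Lambda_jq\cdot\#I'\qquad(I'\subset I),
$$
with equality for $I'=I$. Apply the weighted form of Hall's theorem (max-flow min-cut) to the finitely many atoms generated by the $S_i$. It gives disjoint measurable sets $S_i'\subset S_i$, each of measure $\Lambda_jq$. By the equality for $I'=I$, these cover $S$ up to a null set.

Set $\pi(z,x)=1_{Q_i}(x)/q$ for $z\in S_i'$. Then $\int\pi(z,x)\,dx=1$ for almost every $z\in S$, and $\int\pi(z,x)\,dz=\Lambda_j$ for almost every $x\in K'$. Moreover, $\pi$ vanishes unless $|x-z|\le(\rho+\rho_0)/2$, and this radius is less than $1/\sqrt2$.

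Proposition 7, applied to $K'$, gives $\alpha\ell_j\ge2$. Using $e^{-x}\le1-x+x^2/2$ and $\ell_j\ge1$, we obtain
$$
\ell_{j-1}\le\ell_je^{-2h/\ell_j}\le\ell_j-2h+2h^2.
$$
Summing over $j$ gives $\ell_J\ge1+2\rho_0(1-h)$. By (15), this contradicts $\ell_J\le1+2\rho-\eta$. ∎

## 5. The plane: proof of Theorem 3

This section is independent of Sections 2–4. The certificate of [1] has slack at high frequencies, and we show that a 1-avoiding set must have Fourier mass there.

**What we quote from [1].** It suffices to treat a periodic measurable 1-avoiding set $A\subset\mathbb R^2$. Let $\delta$ be its density. The density of $A\cap(A-y)$, averaged over $|y|=r$, equals $\sum_{t\ge0}\kappa(t)J_0(tr)$. Here $\kappa\ge0$, $\sum_t\kappa(t)=\delta$ and $\kappa(0)=\delta^2$.

Tables 1 and 2 of [1] specify a function
$$
W(t)=1.0593836\ldots+w_0J_0(t)+\sum_{i,j}w_2(i,j)J_0(t|x_i-x_j|),
$$
called $\varphi$ in Section 8 there. That section and the proof of Proposition 1 of [1] establish
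$$
\sum_t\kappa(t)W(t)\le w_T+10^{-5}<0.24698263,\qquad W(t)\ge0.99994\quad(t\ge0). \tag{16}
$$

**Two further properties of $W$.** Adding the tabulated coefficients gives $W(0)>0.999999$.

Next, $w_0<0.379$. Reading Table 2 row by row, the 26 numbers $1000\,|w_2(i,j)|\,|x_i-x_j|^{-1/2}$ are at most
$$
\begin{gathered}
17,\ 68,\ 18,\ 46,\ 63,\ 1,\ 22,\ 16,\ 120,\ 71,\ 93,\ 12,\ 81,\\
11,\ 15,\ 60,\ 22,\ 153,\ 55,\ 54,\ 33,\ 37,\ 69,\ 14,\ 61,\ 173.
\end{gathered}
$$
Their sum is 1385. The classical bound $|J_0(x)|\le\sqrt{2/(\pi x)}$ [11, Theorem 7.31.2] now gives, for $t>0$,
$$
W(t)\ge1.059-1.764\sqrt{2/(\pi t)}\ge1+0.059\left(1-24/\sqrt t\right). \tag{17}
$$

**A high-frequency inequality.** The density of $A\setminus(A-y)$ is a subadditive function of $y$, and it equals $\delta$ when $|y|=1$. Its average over $|y|=r$ is
$$
q(r)=\sum_t\kappa(t)(1-J_0(tr)).
$$
Subadditivity gives $q(4r)\le4q(r)$. For $0<r<1$, a unit vector is a sum of $\lceil1/r\rceil$ vectors of length $r$. Averaging over rotations gives $q(r)\ge\delta/\lceil1/r\rceil$. Hence $q(r)\ge\delta(r-r^2)$ for all $r>0$, the case $r\ge1$ being trivial.

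Put $a=1/(10\cdot576^2)$, let $Y$ be a centred planar Gaussian vector with covariance $2aI$, and let
$$
\Psi(x)=(1-e^{-x})-\tfrac18(1-e^{-16x}).
$$
We have $\mathbb EJ_0(t|Y|)=e^{-at^2}$, $\mathbb E|Y|=\sqrt{\pi a}$ and $\mathbb E|Y|^2=4a$. Therefore
$$
\sum_t\kappa(t)\Psi(at^2)=\mathbb E\left[q(|Y|)-\tfrac18q(4|Y|)\right]\ge\frac\delta2\left(\sqrt{\pi a}-4a\right)\ge0.000485\,\delta. \tag{18}
$$

**Comparison with $W$.** We claim that
$$
W(t)\ge0.99994+\tfrac1{30}\Psi(at^2)\qquad(t\ge0). \tag{19}
$$
The derivative $\Psi'(x)=e^{-x}-2e^{-16x}$ is at most 1. It changes sign once, from negative to positive, at a point below $0.1$. Also $\Psi(0)=0$ and $\Psi(0.1)<0$. So $\Psi\le0$ on $[0,0.1]$, and (16) proves (19) for $t\le576$.

For $t\ge576$, put $y=\sqrt t/24\ge1$, so that $at^2=y^4/10$. By (17), it suffices to show that $\Psi(y^4/10)\le1.77(1-1/y)$. There are three ranges.

- For $1\le y\le5/3$, use $\Psi(y^4/10)\le(y^4-1)/10$ and $y(y+1)(y^2+1)<17.7$.
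- For $5/3\le y\le2$, the left side is at most $\Psi(1.6)<0.68$, and the right side is at least $0.708$.
- For $y\ge2$, the left side is at most $7/8$, and the right side is at least $0.885$.

This proves (19). At $t=0$ it holds with at least $0.000059$ to spare.

**Conclusion.** Sum (19) against $\kappa$, and use (16), (18) and $\kappa(0)=\delta^2$:
$$
0.24698263>(0.99994+0.0000161)\,\delta+0.000059\,\delta^2.
$$
The right side increases with $\delta$ and exceeds $0.2469827$ at $\delta=0.24699$. Hence $\delta<0.24699$. ∎
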